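\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\T}{\mathbb{T}^3}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\par\medskip\noindent\textit{#1}\par\smallskip\noindent}

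\begin{document}
\title{Finite-time Singularity Formation for Smooth Solutions to the Unforced Hypodissipative Navier--Stokes System}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the $3D$ incompressible Navier--Stokes system with dissipation $\nu(-\Delta)^{\alpha/2}$, on the flat torus and with no external force, has smooth solutions which become singular in finite time. This holds for every $\nu>0$ and every sufficiently small $\alpha>0$. The data can be taken in a Gevrey class, they are dense in the energy space, and the velocity gradient becomes unbounded at a single point. As in recent constructions for the Euler equations, the solution is a cascade of oscillating shear layers. Two new facts allow the cascade to survive dissipation. The first concerns an ODE: there is a degenerate position of a layer, inherited by the next layer, in which a wave of frequency $k$ is amplified by the exponential of a power of $k$. The second is a stability estimate near a thin layer, valid in both directions of time, whose growth rate does not depend on the strength of the layer. The classical case $\alpha=2$ is not reached.
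\end{abstract}
\tableofcontents

\section{Introduction}

The global regularity problem asks whether a smooth incompressible flow can produce a singularity by itself. The first singular solutions of finite energy all received some help. In the work of Elgindi and Jeong on the Boussinesq system \cite{EJ}, which is our starting point, the domain has a corner. In later works the data have limited regularity, or there is a solid wall, or there is an external force. For inviscid fluids all of these were removed in 2026 \cite{OE,ABC,CHX,SWZ}. For the Navier--Stokes system, with either full or fractional dissipation, the singular solutions in the literature are driven by a force \cite{CMZZ,ONS,LR}.

There is a simple reason why the force is harder to remove in the presence of dissipation. A force can create a wave of frequency $k$ at the moment it is needed. If the wave is placed in the initial data instead, it has to wait for a time of order one, and meanwhile the dissipation reduces it by a factor like $\exp(-\nu k^\alpha)$. The gains used in the Euler cascades are of size $\exp((\log k)^C)$, which does not compensate for this loss for any $\alpha>0$. In this paper we build a cascade which does. Informally, the result is the following.

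\begin{center}\emph{If the order of the dissipation is small enough, then every smooth periodic flow is uniformly close to a smooth flow which becomes singular in finite time, with no force and no boundary, whatever the value of the viscosity.}\end{center}

\subsection{The hypodissipative Navier--Stokes system}

Let $\T=\mathbb R^3/(2\pi\Z)^3$ and $\Lambda=(-\Delta)^{1/2}$. We consider
\begin{equation}\label{NS}
\partial_tu+u\cdot\nabla u+\nabla\pi+\nu\Lambda^\alpha u=0,\qquad \dv u=0\qquad\text{on }\T .
\end{equation}
The Navier--Stokes system is the case $\alpha=2$ and the Euler system is the case $\nu=0$. Smooth divergence-free data give a unique smooth solution on a maximal interval $[0,T_*)$. For $\nu>0$ the kinetic energy is dissipated, and $T_*=\infty$ if the data are small in $H^3$ or if $\alpha\ge5/2$ \cite{Lions}.

\subsection{Analogy with the Boussinesq system}

The instability that we use is a buoyancy instability in disguise. Write the Euler equations in a frame rotating about the $x_3$-axis with angular velocity $\kappa$, and consider flows independent of $x_1$. Then $\rho=2\kappa(u_1-2\kappa x_2)$ is transported, and $(u_2,u_3)$ solves the $2D$ Boussinesq system with density $\rho$ and gravity in the direction $-x_2$. A strong shear $u_1=Sx_2$ with $\kappa>0$ corresponds to heavy fluid above light fluid, and perturbations grow at the rate $\sqrt{2\kappa S}$. In our construction the shear is that of a thin layer, and the rotation is the slow turning of this layer by the larger scales.

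\subsection{Main result}

\begin{mainthm}[Singularity formation for smooth data]\label{thmA}
There is $\alpha_0>0$ such that, for every $0<\alpha\le\alpha_0$ and every $\nu>0$, there is a divergence-free $u_0\in C^\infty(\T)$ whose solution to \eqref{NS} has $T_*<\infty$ and satisfies
\begin{equation}\label{blow}
\lim_{t\to T_*}\|\nabla u(t)\|_{L^\infty}=\infty,\qquad \int_0^{T_*}\|\nabla u(t)\|_{L^\infty}\,dt=\infty .
\end{equation}
\end{mainthm}

This is a consequence of a more precise statement.

\begin{mainthm}[Density and shape of the singularities]\label{thmB}
For each $0<\beta<1$ there are $\alpha_0>0$, $s<\infty$ and $\beta'\in(\beta,1)$ with the following property. Let $0<\alpha\le\alpha_0$, $\nu\ge0$ and $\varepsilon>0$, and let $\bar u\in C^\infty(\T)$ be divergence-free. Then there is a divergence-free $u_0\in C^\infty(\T)$ with $\|u_0-\bar u\|_{C^\beta}<\varepsilon$ whose solution to \eqref{NS} has $T_*<\varepsilon$ and satisfies \eqref{blow}. Moreover:
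\begin{enumerate}
\item $u_0$ is of Gevrey class $s$, that is, $\|\nabla^mu_0\|_{L^\infty}\le B^{m+1}(m!)^s$ for some $B$ and all $m$;
\item $u\in C([0,T_*];C^\beta(\T))$, but $u(T_*)\notin C^{\beta'}(\T)$;
\item there is $x_*\in\T$ such that $\nabla u$ is continuous on $([0,T_*]\times\T)\setminus\{(T_*,x_*)\}$.
\end{enumerate}
\end{mainthm}

\begin{corollary}
For small $\alpha>0$ and any $\nu\ge0$ and $\varepsilon>0$, the smooth data whose solution becomes singular before time $\varepsilon$ are dense in the space of divergence-free fields in $L^2(\T)$.
\end{corollary}

\begin{remark}
We comment on the scope of these results.
\begin{itemize}
\item The number $\alpha_0$ given by the proof is very small, and we have not computed it. Our solutions have bounded velocity, so the mechanism cannot work for $\alpha=2$.
\item For $\nu>0$ the $C^\beta$ norm cannot be replaced by the $H^3$ norm, since small data in $H^3$ give global solutions. We do not claim that the singularities are stable.
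\item The case $\nu=0$ is included. For the Euler equations Theorem \ref{thmB} gives blow-up from Gevrey data, near any smooth field, in every $C^\beta$ with $\beta<1$.
\end{itemize}
\end{remark}

\subsection{Some ingredients of the proofs}

\subsubsection{A degenerate position which reproduces itself}

A short wave with wave vector $\xi$ and amplitude $b$ evolves by an ODE driven by the velocity gradient $M$ of the flow which carries it. At its center the wave is a shear $b\otimes\xi$. The effect of this shear on a still shorter wave depends on two numbers: the component $\kappa$ of $Mb/|b|$ along $\xi$, and its component $\tau$ along $b\times\xi$. The first is the rotation rate above. The second turns the new wave vector out of the unstable direction and ends the growth. This much is in \cite{OE,ABC}, where $\tau$ is kept positive and is decreased slowly from one layer to the next.

We work instead just before a \emph{simple zero} of $\tau$. There the gain is the exponential of a power of the shear. The main point of Section \ref{sec:ode} is that the number $\tau$ of the new wave then has a simple zero too. The reason is that a certain discriminant, which is conserved when $\tau$ is constant, increases when $\tau$ decreases. Consequently all parameters of the cascade can be fixed powers of one another, and the gain exceeds $\exp(\nu k^\alpha)$ when $\alpha$ is small.

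\subsubsection{Stability of thin layers}

A layer with shear $A$ can have Kelvin--Helmholtz modes which grow at a rate of order $A$, much faster than the wave we wish to amplify. In \cite{OE,ABC} they are avoided by solving a two-point boundary value problem for the particle displacement. This relies on the variational structure of the Euler equations and on a one-sided bound for the pressure Hessian. We use neither. We show that a perturbation which is analytic \emph{along} the layer, on a scale much larger than its thickness, grows at a rate that does not involve $A$. The proof is a short estimate in a weighted Wiener norm with half a negative derivative. It treats the dissipation as a perturbation, so it also holds backward in time. We may therefore prescribe each wave shortly before it is needed and solve back to $t=0$.

\subsubsection{Scheme of the proof}

We construct exact analytic solutions $u_{n+1}=u_n+w_n$ on slowly shrinking intervals $[0,T_n]$, where $w_n$ is a localized wave. As in \cite{EJ}, the argument consists of a well-posedness result in suitable spaces, the analysis of a reduced system, and a localization. The reduced system shows that $\nabla w_n$ can be very large at time $T_n$ although $w_n$ is exponentially small a short time earlier. The localization turns a solution of the reduced system into a solution of \eqref{NS}. The series $\sum w_n$ then converges in a Gevrey class before $T_*=\lim T_n$, and its sum is not Lipschitz at $T_*$.

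\subsection{Previous results}

\subsubsection*{Inviscid singularities}
Luo and Hou \cite{LH} found numerically a singularity of the axisymmetric Euler equations at a wall. Elgindi and Jeong proved blow-up in domains with corners \cite{EJ,EJ2}, Elgindi proved it for $C^{1,\gamma}$ velocities on $\mathbb R^3$ \cite{E}, and Chen and Hou gave a computer-assisted proof for smooth data with a wall \cite{CH}. Blow-up from smooth data without force or boundary was obtained by OpenAI on $\mathbb R^3$ \cite{OE} (see the exposition \cite{Z}) and by Alp\"oge, Buckmaster and Coiculescu on $\T$ \cite{ABC}. It was then obtained for the Boussinesq system by Chen, Hou and Xiang \cite{CHX}, and for axisymmetric flows by Shao, Wei and Zhang \cite{SWZ}. In \cite{SWZ} the blow-up time is arbitrarily short and the data are uniformly close to any given flow without swirl.

\subsubsection*{Dissipative singularities}
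C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZZ} proved blow-up for the system \eqref{NS} on $\mathbb R^3$ with $\alpha<(22-8\sqrt7)/9$ and a force in $L^1_tC_x^{1,\epsilon}\cap L^\infty_tL^2_x$. Blow-up for $\alpha=2$ with a smooth force is due to OpenAI \cite{ONS}; see also \cite{LR}, and \cite{CCN} on the density of such forces. Tao \cite{Tao} proved unforced blow-up for an averaged nonlinearity. The authors of \cite{ABC} report unpublished work on the hypodissipative system, in which much of their argument for removing the force was developed. We have not seen that work, and we know of no publicly available proof of Theorem \ref{thmA}.

\subsubsection*{Methods that we borrow}
The cascade of layers is due to C\'ordoba and Mart\'inez-Zoroa \cite{CMZ,CMZ2}. The ODE for short waves is that of \cite{CC,FV,LiH}. From \cite{OE,ABC,Z} we take the amplification of a wave by the preceding shear, the moving frame in which it is computed, and the use of a very long expansion followed by an exponentially small correction. Stopping a layer at the zero of an amplitude also occurs in \cite{CHX,SWZ}, for a different quantity. Norms with a variable radius of analyticity are classical \cite{FT,LO}, as is the fact that tangential analyticity controls the Kelvin--Helmholtz instability \cite{SSBF}. No theorem from these papers is used in the proofs below.

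\subsection{Organization of the paper}
Section \ref{sec:prelim} introduces the norms and proves two lemmas on the nonlocal operators. Section \ref{sec:lwp} contains the well-posedness result near a layer, and Section \ref{sec:ode} the analysis of the ODE. In Section \ref{sec:wave} we construct exact localized waves. Theorems \ref{thmA} and \ref{thmB} are proved in Section \ref{sec:blow}.

\subsection*{Notations}
We write $(\nabla u)_{ij}=\partial_ju_i$, $b\otimes\xi=b\xi^T$ and $\jp\eta=\max(1,|\eta|)$. On $\mathbb C^3$ the dot product is bilinear and $|\cdot|$ is the Hermitian norm. The Leray projection $\PP$ has symbol $\Pi(\eta)=I-\eta\otimes\eta/(\eta\cdot\eta)$, with $\Pi(0)=I$. All time intervals have length at most one.

The letter $C$ denotes absolute constants. They never depend on $\alpha$, $\nu$ or on the parameters below, and only finitely many of them occur. We fix an integer $Q$ much larger than all of them. For an integer $P$, always assumed large in terms of $Q$, we set
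\begin{equation}\label{par}
A=P^Q,\quad k=A^Q,\qquad P'=k^Q,\quad A'=P'^Q,\quad k'=A'^Q,\qquad \ell=A^{1/400}.
\end{equation}
Here $P$ will bound a background flow, $A$ and $k$ will be the shear and the frequency of a layer, and primes refer to the next layer. We assume throughout that
\begin{equation}\label{alpha}
0<\alpha\le Q^{-6},\qquad 0\le\nu\le P^{1/2},\qquad\text{so that}\qquad \nu k'^{\,3\alpha}\le P .
\end{equation}

\section{Preliminaries}\label{sec:prelim}

Let $\Sigma_\rho=\{a\in\mathbb C^3:|\Im a|<\rho\}$.

\begin{definition}
Let $u$ be a smooth real solution of \eqref{NS} on $[0,T]$. Let $X(t)$ be a family of volume-preserving diffeomorphisms with $\partial_tX=u\circ X$ and $X-\id$ periodic; we do not require $X(0)=\id$. Given $R\ge2$, we call $u$ (with its flow $X$) \emph{$R$-regular} if $\partial_t^i\nabla^j(X-\id)$ extends holomorphically to $\Sigma_{1/R}$ and is bounded there by $R$, for $i\le2$ and $j\le1$.
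\end{definition}

We write $F=\nabla X$. Since $\det F=1$, the matrices $F^{\pm1}$, $\nabla u\circ X=\dot FF^{-1}$ and their time derivatives are bounded by $R^C$. By Cauchy's estimate, $X(t)$ is bi-Lipschitz with constant $R^C$ on a strip $\Sigma_{R^{-C}}$.

Let $K\in\Z^3$ with $k/2\le|K|\le2k$. Put $|z|_K=(|z|^2+|K\cdot z|^2)^{1/2}$ and let $|\cdot|_*$ be the dual norm. It is obtained from the Euclidean norm by dividing the component along $K$ by $(1+|K|^2)^{1/2}$. Hence
\begin{equation}\label{geom}
|K|_*\le1,\qquad |\eta|_*\le|\eta|\le3k|\eta|_*,\qquad |\eta\times\omega|\le3k|\eta|_*|\omega|_* .
\end{equation}
For periodic functions we use the tubes and the norms
\[
\mathcal T_K(\rho)=\{a\in\mathbb C^3:|\Im a|_K<\rho\},\qquad [f]_{K,\rho}=\sum_{\eta\in\Z^3}e^{\rho|\eta|_*}|\hat f(\eta)| .
\]
This is an algebra norm which controls the supremum on $\mathcal T_K(\rho)$. Conversely, shifting the contour gives $|\hat f(\eta)|\le e^{-\rho|\eta|_*}\sup_{\mathcal T_K(\rho)}|f|$, and similarly on strips. So for holomorphic $f,g$, for $j\in\Z$ and $0<\rho'<\rho\le1$,
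\begin{equation}\label{sup}
[f]_{K,\rho'}\le \frac{Ck}{(\rho-\rho')^3}\sup_{\mathcal T_K(\rho)}|f|,\qquad
[e^{ijK\cdot a}g]_{K,\rho}\le \frac{Ce^{|j|}}{\rho^3}\sup_{\Sigma_{2\rho}}|g| .
\end{equation}

\begin{lemma}[Nonlocal operators in Lagrangian variables]\label{lem:op}
Let $u$ be $R$-regular. Set $\mathcal Pf=(\PP(f\circ X^{-1}))\circ X$ and $\mathcal Lf=(\Lambda^\alpha(f\circ X^{-1}))\circ X$. The matrices of these operators in the Fourier basis satisfy
\[
|\mathcal P_{\eta'\eta}|\le R^Ce^{-|\eta-\eta'|/R^C},\qquad |\mathcal L_{\eta'\eta}|\le R^C|\eta|^\alpha e^{-|\eta-\eta'|/R^C}.
\]
Only the bound on $F$ is used.
\end{lemma}

\begin{proof}
With $G=F^{-1}F^{-T}$ we have $\mathcal P=I-F^{-T}\nabla(\dv G\nabla)^{-1}\dv F^{-1}$. Replace $F$ by $F(\cdot+z)$, where $z\in\mathbb C^3$ and $|z|\le R^{-C}$. Then $\Re G\ge R^{-C}$, so the Lax--Milgram lemma gives a holomorphic family $\mathcal P_z$ of operators on $L^2$ of norm at most $R^C$. The matrix of $\mathcal P_z$ is $e^{i(\eta'-\eta)\cdot z}\mathcal P_{\eta'\eta}$ for real $z$, hence for all $z$. Take $z$ imaginary and parallel to $\eta-\eta'$.

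The integral formula for $\Lambda^\alpha$, whose constant satisfies $c_\alpha\le C\alpha$, gives
\[
e^{-i\eta\cdot a}\mathcal Le^{i\eta\cdot a}=c_\alpha\int_{\mathbb R^3}\frac{1-e^{i\eta\cdot z}}{q(a,z)^{(3+\alpha)/2}}\,dz,\qquad q=(X(a+z)-X(a))\cdot(X(a+z)-X(a)).
\]
For real $a$ we have $q\ge R^{-C}|z|^2$, and $|q(a,z)-q(\Re a,z)|\le R^C|\Im a||z|^2$. So the right side is holomorphic in $a$ on a strip $\Sigma_{R^{-C}}$ and bounded there by $R^C|\eta|^\alpha$. This bounds its Fourier coefficients as claimed.
\end{proof}

The operators of multiplication by $F^{\pm1}$, $\dot F$ and $\nabla F$ obey the same bound as $\mathcal P$. All Fourier weights $\mu$ used below satisfy $\mu(\eta')\le C\jp{\eta-\eta'}^Ce^{\rho|\eta-\eta'|}\mu(\eta)$. So when $\rho\le R^{-C}$, these operators have norm at most $R^C$ for $\sum\mu|\hat f|$, and the same holds for $\mathcal L$ with the loss of a weight $\jp\eta^\alpha$.

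The next lemma replaces the nonlocal operators by differential operators when they act on oscillating functions. Let $N=A'$ and $\varrho=k'^{-2/3}$. Let $\Phi(\eta)$ be either $\Pi(\eta)$, of order $d=0$, or $(\eta\cdot\eta)^{\alpha/2}$, of order $d=\alpha$. We call a phase $\varphi$ \emph{admissible} at $x\in\mathbb C^3$ if it is holomorphic with $|\nabla\varphi|\le Nk'$ on the complex ball $B(x,1/N)$, and $|\Re\nabla\varphi(x)|\ge\max(k'/N,\,4|\Im\nabla\varphi(x)|)$. Put $\varphi_x(y)=\varphi(x+y)-\varphi(x)-\nabla\varphi(x)\cdot y$, and for $1\le|j|\le N$ define
\[
\Phi_jg(x)=\sum_{|\mu|<N}\frac{\partial^\mu\Phi(j\nabla\varphi(x))}{\mu!}\,(-i\partial_y)^\mu\big[e^{ij\varphi_x(y)}g(x+y)\big]_{y=0}.
\]
In the two cases we write $\Pi_j$ and $\Lambda^\alpha_j$.

\begin{lemma}[Nonlocal operators on oscillating functions]\label{lem:osc}
\begin{enumerate}
\item If $\varphi$ is admissible at $x$ and $g$ is holomorphic on $B(x,\varrho)$, then
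\[
|\Phi_jg(x)-\Phi(j\nabla\varphi(x))g(x)|\le N^Ck'^{\,d-1/3}\sup_{B(x,\varrho)}|g| .
\]
\item Suppose that $\varphi$ is real on $\mathbb R^3$ and admissible at every real point, that $e^{i\varphi}$ and $g$ are periodic, and that $g$ is holomorphic with $|g|\le1$ on $\Sigma_{1/N}$. Then $|\Phi(D)(e^{ij\varphi}g)-e^{ij\varphi}\Phi_jg|\le k'^{-N/5}$ on $\T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eta_0=j\nabla\varphi(x)$. On $|y|\le2\varrho$ we have $|j\varphi_x|\le N^Ck'\varrho^2\le1$. Cauchy's estimate gives $|\partial^\mu\Phi(\eta_0)|\le C^{1+|\mu|}\mu!|\eta_0|^{d-|\mu|}$. Applying it also to the bracket and using $\mu!\le N^{|\mu|}$, we bound the term of index $\mu$ by $C|\eta_0|^d(CN^2k'^{-1/3})^{|\mu|}\sup|g|$. Summing over $\mu\ne0$ proves the first claim.

For the second, fix a real $x$. Take a cut-off $\chi(y)$ supported in $|y|\le\varrho$, equal to one on $|y|\le\varrho/2$, with $|\partial^\mu\chi|\le(CN/\varrho)^{|\mu|}$ for $|\mu|\le N+4$. Split $(e^{ij\varphi}g)(x+y)$ using $\chi$ and $1-\chi$.

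The first piece is $e^{ij\varphi(x)}e^{i\eta_0\cdot y}H(y)$ with $H=\chi e^{ij\varphi_x}g(x+\cdot)$. Its Fourier coefficients are at most $(CN/\varrho)^{N+4}\jp{\eta-\eta_0}^{-N-4}$. If we replace $\Phi$ by its Taylor polynomial of degree $N-1$ at $\eta_0$ and evaluate at $y=0$, we get exactly $e^{ij\varphi(x)}\Phi_jg(x)$. The Taylor remainder is at most $C^N|\eta_0|^{d-N}|\eta-\eta_0|^N$ for all real $\eta$: this follows from Cauchy's estimate if $|\eta-\eta_0|\le|\eta_0|/C$, and by bounding each term separately otherwise. So the error is at most $k'^C(CN^2k'^{-1/3})^N$.

The second piece contributes $\int_{\T}\mathcal K(y)(1-\chi(y))(e^{ij\varphi}g)(x+y)\,dy$. Away from the origin, the kernel $\mathcal K$ is $-c_\alpha\sum_l|y+2\pi l|^{-3-\alpha}$ or, up to sign, the Hessian of the Green's function, which is harmonic. In both cases $|\partial^\mu\mathcal K(y)|\le C^{1+|\mu|}\mu!|y|^{-3-d-|\mu|}$ on $[-\pi,\pi]^3$. Integrate by parts $N$ times with the vector field $\nabla\varphi/(ij|\nabla\varphi|^2)$, whose derivatives of order $n\le N$ are at most $N^{C(n+1)}/k'$. We obtain at most $(CN)^N$ terms, each bounded by $k'^C(N^Ck'^{-1/3})^N$. Since $k'=N^Q$, the claim follows.
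\end{proof}

\section{Well-posedness near a thin layer}\label{sec:lwp}

In this section $R$ is any number with $\max(2,\nu k^{3\alpha})\le R\le P$, and $u$ is $R$-regular on $[0,T]$.

\begin{definition}
A \emph{layer} over $u$, with wave vector $K$ and radius $1/R$, is a real divergence-free field $w$, continuous in time, such that $W=F^{-1}(w\circ X)$ satisfies
\begin{equation}\label{layer}
[W(t)]_{K,1/R}\le A^2/k,\qquad [K\cdot W(t)]_{K,1/R}\le k^{-1/10}\qquad(0\le t\le T).
\end{equation}
When the radius is not mentioned, $R=P$.
\end{definition}

Since $X$ preserves volume, $W$ is divergence-free.

\subsection{A bilinear estimate}

Define
\[
\|Z\|_\rho=\sum_\eta\jp\eta^{-1/2}(1+|\eta|_*)e^{\rho|\eta|_*}|\hat Z(\eta)|,
\]
and let $\|Z\|_\rho^+$ be the same sum with one more factor $1+|\eta|_*$. By \eqref{geom}, $[Z]_{K,\rho}\le Ck^{1/2}\|Z\|_\rho$. The gradient of $W$ may be of size $A^2$, but in this norm the stretching term is small.

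\begin{lemma}\label{lem:bil}
Let $w$ be a layer of radius $1/R$, let $\rho\le1/(2R)$, and let $Z$ be divergence-free. Then
\begin{align}
\|W\otimes Z\|_\rho+\|Z\cdot\nabla W\|_\rho+\|W\cdot\nabla Z\|_\rho&\le k^{-1/25}\|Z\|_\rho^+,\label{bil1}\\
\|Z\otimes Z\|_\rho+\|Z\cdot\nabla Z\|_\rho&\le Ck^2\|Z\|_\rho\|Z\|_\rho^+.\label{bil2}
\end{align}
\end{lemma}

\begin{proof}
Consider single modes $\mathsf ze^{i\eta\cdot a}$ and $\mathsf we^{i\omega\cdot a}$ with $|\mathsf z|=1$ and $\mathsf z\cdot\eta=\mathsf w\cdot\omega=0$. Put $\eta'=\eta+\omega$ and $J=(\jp\eta/\jp{\eta'})^{1/2}$. We claim that
\begin{equation}\label{mode}
J\big(|\mathsf w|+|\mathsf w||\mathsf z\cdot\omega|+|\mathsf w\cdot\eta|\big)\le C(1+|\eta|_*)(1+|\omega|_*)\big(k^{19/20}|\mathsf w|+k^{1/20}|\mathsf w|_K\big).
\end{equation}
For the first term, use $J\le C\jp\omega^{1/2}$ and \eqref{geom}. For the second, suppose that $\eta,\eta'\neq0$. Then $|\mathsf z\cdot\omega|=|\mathsf z\cdot\eta'|\le|\eta\times\eta'|/|\eta|$, and so
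\[
J|\mathsf z\cdot\omega|\le\frac{|\eta\times\eta'|}{(|\eta||\eta'|)^{1/2}}\le|\eta\times\eta'|^{1/2}=|\eta\times\omega|^{1/2}\le(3k|\eta|_*|\omega|_*)^{1/2}.
\]
If $\eta=0$ the left side is at most $|\omega|^{1/2}$, and if $\eta'=0$ it vanishes. For the third term, $|\mathsf w\cdot\eta|\le|\mathsf w|_K|\eta|_*$ is enough when $J^2\le2$. When $J^2>2$ we have $\jp\eta=|\eta|\le2|\omega|$, and
\[
J^2|\mathsf w\cdot\eta|^2\le\frac{2|\omega|}{\jp{\eta'}}|\mathsf w\cdot\eta'||\mathsf w\cdot\eta|\le6k|\omega|_*|\eta|_*|\mathsf w||\mathsf w|_K .
\]
This proves \eqref{mode}. The weight $(1+|\eta|_*)e^{\rho|\eta|_*}$ is submultiplicative. Summing over the modes and using \eqref{layer}, we get \eqref{bil1} with the constant $CR^2A^2k^{-1/20}\le k^{-1/25}$.

For \eqref{bil2}, note that $\jp\eta^{-1/2}(1+|\eta|_*)$ lies between $(3k)^{-1/2}$ times and twice the submultiplicative weight $(1+|\eta|_*)^{1/2}$, and that $|\eta|\le3k|\eta|_*$.
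\end{proof}

\subsection{Solving forward and backward in time}

For $\iota\in\{0,1\}$ and $t_a\in[0,T]$ consider
\begin{equation}\label{pert}
\partial_tz+\PP\big((u+w)\cdot\nabla z+z\cdot\nabla(u+w)+\iota\,z\cdot\nabla z\big)+\nu\Lambda^\alpha z=\PP f,\qquad z(t_a)=0 .
\end{equation}

\begin{proposition}\label{prop:lwp}
There is an absolute constant $C_1$ with the following property. Let $w$ be a layer of radius $1/R$ over $u$. Let $\rho(t)=\rho_0-\gamma|t-t_a|$, where $\gamma\ge k^{-1/30}$ and $2\gamma\le\rho_0\le R^{-C_1}$. Let $f$ be real and continuous, with $\|f\circ X(t)\|_{\rho(t)}$ bounded. If $\iota=1$, assume that this bound is at most $k^{-4}\exp(-R^{C_1})$. Then \eqref{pert} has a real divergence-free solution on all of $[0,T]$, and $Z=F^{-1}(z\circ X)$ satisfies
\begin{equation}\label{lwp}
\|Z(t)\|_{\rho(t)}\le R^{C_1}\Big|\int_{t_a}^t\exp(R^{C_1}|t-s|)\,\|f\circ X(s)\|_{\rho(s)}\,ds\Big| .
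\end{equation}
\end{proposition}

\begin{proof}
The field $u\cdot\nabla z-z\cdot\nabla u$ is divergence-free, so
\begin{equation}\label{comm}
\PP(u\cdot\nabla z+z\cdot\nabla u)=u\cdot\nabla z-z\cdot\nabla u+2\PP(z\cdot\nabla u).
\end{equation}
Therefore \eqref{pert} is equivalent to
\[
\partial_tZ=-F^{-1}\mathcal P\big[2\dot FZ+(W+\iota Z)\cdot\nabla(FZ)+Z\cdot\nabla(FW)-f\circ X\big]-\nu F^{-1}\mathcal L(FZ).
\]
The right side is divergence-free whenever $Z$ is. Project the equation onto the modes $|\eta|\le n$. This gives an ODE for a real divergence-free trigonometric polynomial $Z$. We estimate it by Lemmas \ref{lem:op} and \ref{lem:bil} and by the inequality
\[
\nu\jp\eta^\alpha\le R(1+k^{-3}|\eta|)\le R(1+3k^{-2}|\eta|_*).
\]
With all norms taken at radius $\rho(t)$, the derivative of $\|Z\|$ in the direction away from $t_a$ is at most
\[
-\gamma\|Z\|^++R^C\big(\|Z\|+\|f\circ X\|\big)+R^C\big(k^{-1/25}+\iota k^2\|Z\|\big)\|Z\|^+ .
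\]
As long as $\iota\|Z\|\le k^{-3}$, the last term is absorbed by the first, and Gronwall's lemma gives \eqref{lwp}. When $\iota=1$, \eqref{lwp} in turn gives $\|Z\|\le R^{C_1}k^{-4}<k^{-3}$. So the approximations exist on $[0,T]$ and satisfy \eqref{lwp}. They and their time derivatives are bounded in a fixed analytic norm. A subsequence converges to a solution, which satisfies \eqref{lwp} by Fatou's lemma.
\end{proof}

\subsection{The flow of a layer}

Let $Y(t)$ be the flow of $W$ with $Y(0)=\id$. Then $X^+=X\circ Y$ is a flow of $u^+=u+w$, and we always use this one. Write $F^+=\nabla X^+$.

\begin{lemma}\label{lem:flow}
Let $w$ be a layer over a $P$-regular solution $u$. On $\mathcal T_K(1/(4P))$ the maps $Y^{\pm1}$ are holomorphic and $2$-Lipschitz for $|\cdot|_K$, and
\[
|\partial_tY|_K\le2k^{-1/10},\qquad|Y^{\pm1}-\id|_K\le2k^{-1/10},\qquad|F^+|+|\partial_tF^+|\le A^3 .
\]
On $\T$ we have $|w|\le A^3/k$ and $|\nabla w|\le A^3$. If $u^+$ solves \eqref{NS}, then it is $k^C$-regular.
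\end{lemma}

\begin{proof}
On $\mathcal T_K(1/P)$ we have $|W|_K\le2k^{-1/10}$ and $|W|\le A^2/k$. By Cauchy's estimate, on $\mathcal T_K(1/(2P))$,
\[
|(\nabla W)z|_K\le CPk^{-1/10}|z|_K,\qquad|(\nabla W)z|\le CPA^2k^{-1}|z|_K .
\]
The claims on $Y^{\pm1}$ follow from the bounds in $|\cdot|_K$. The second inequality then gives $|(\partial_t\nabla Y)z|\le CPA^2k^{-1}|z|_K\le CPA^2|z|$. This yields the bounds on $F^+=(F\circ Y)\nabla Y$, and those on $w$ follow from $w\circ X=FW$. The tube contains $\Sigma_{k^{-2}}$, so for the last claim it only remains to estimate
\[
\partial_t^2X^+=\big[(I-\PP)(u^+\cdot\nabla u^+)-\nu\Lambda^\alpha u^+\big]\circ X^+ .
\]
By Lemma \ref{lem:op} for $X^+$, this function and its gradient are bounded by $k^C$ on a strip $\Sigma_{k^{-C}}$.
\end{proof}

\section{Analysis of the ODE system}\label{sec:ode}

Let $M(t)$ be a $C^1$ traceless real matrix on $[0,T]$ and let $\lambda(t)\ge0$ be continuous. A \emph{ray} for $M$ with damping $\lambda$ is a solution $(\xi,b)$, with $\xi$ and $b$ real and nonzero, of
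\begin{equation}\label{ray}
\dot\xi=-M^T\xi,\qquad \dot b=-Mb+2\frac{\xi\cdot Mb}{|\xi|^2}\xi-\lambda b,\qquad\xi\cdot b=0 .
\end{equation}
Any solution of the first equation is called a \emph{covector} for $M$. To a ray we attach an orthonormal frame and two functions:
\[
\bv=b/|b|,\quad\bn=\xi/|\xi|,\quad\be=\pm\bv\times\bn,\qquad\kappa=\bn\cdot M\bv,\quad\tau=\be\cdot M\bv .
\]
The damping multiplies $b$ by a scalar, so it does not affect them. For every covector $\chi$, \eqref{ray} gives
\begin{equation}\label{pair}
\frac d{dt}(\chi\cdot b)=-(2\bv\cdot M\bv+\lambda)\,\chi\cdot b-2\tau|b|\,\chi\cdot\be .
\end{equation}

\begin{definition}
A ray is \emph{$P$-good} on $[0,T]$ if $T\ge1/P$ and, for one choice of the sign of $\be$:
\begin{enumerate}
\item[(G1)] $|\xi(T)|=|b(T)|=1$, and $|b|\le P$, $\lambda\le P$ on $[0,T]$;
\item[(G2)] $\kappa(T)\ge1/P$, $\tau(T)=0$, and $\dot\tau\le-1/P$ on $[T-1/P,T]$;
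\item[(G3)] the covector with $\chi(T)=\be(T)$ satisfies $|\int_t^T\chi\cdot b\,|\ge(T-t)^3/P$ for all $t\in[0,T]$.
\end{enumerate}
\end{definition}

Condition (G2) will produce the amplification. Condition (G3) will guarantee that the next wave meets no strong instability at earlier times. To measure the growth of that wave we use the following notion.

\begin{definition}
Let $(\zeta,c)$ be a ray, and let $U(t,s):\zeta(s)^\perp\to\zeta(t)^\perp$ be the propagator of the second equation of \eqref{ray} without damping. A continuous function $h$ with values in $(0,1]$ is a \emph{majorant} of the ray, based at $t_a$, if $|c(t_a)|\le A^4h(t_a)$ and
\begin{equation}\label{maj}
e^{\ell|t-s|}\big(1+|U(t,s)|\big)\le A^4\,\frac{h(t)}{h(s)}\qquad\text{whenever $s$ lies between $t_a$ and $t$.}
\end{equation}
\end{definition}

\begin{theorem}\label{thm:ode}
Let $u$ be $P$-regular on $[0,T]$, let $M_0(t)=\nabla u(t,X(t,0))$, and let $(\xi,b)$ be a $P$-good ray for $M_0$. Let
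\begin{equation}\label{M}
M=M_0+A\,b\otimes\xi+E,\qquad\operatorname{tr}E=0,\qquad|E|+|\dot E|\le A^{-10}.
\end{equation}
Put $\theta=\ell^{-10}$, $\delta=\ell^{-97}$, $t_a=T-\theta$ and $t_0=T-\delta$. Let $\lambda'$ be continuous with values in $[0,P]$, and let $\zeta$ be a covector for $M$ with
\begin{equation}\label{zeta0}
|\zeta(t_0)-\be(t_0)-\theta^{-1}\bn(t_0)|\le A^{-10}.
\end{equation}
Then there are $T'\in(t_0,T)$ and $c$ such that $(\zeta/|\zeta(T')|,c)$ is an $A^C$-good ray on $[0,T']$ for $M$ with damping $\lambda'$. This ray has a majorant $h$, based at $t_a$, with $h\le e^{-\ell}$ on $[0,t_0]$.
\end{theorem}

The rest of the section is the proof. In it, $f\lesssim g$ and $f=O(g)$ mean $|f|\le P^Cg$, and $f\approx g$ means $P^{-C}g\le f\le P^Cg$. All the factors $P^C$ that occur are less than $\ell^{1/10}$. Recall that $A=\ell^{400}$. We write
\[
I=[t_a,T],\qquad x=t-t_0,\qquad\kappa_T=\kappa(T),\qquad S=A|b||\xi|,\qquad\sigma=(2A\kappa_T)^{1/2}\approx\ell^{200}.
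\]

\subsection{Positivity and amplification}

\step{1. The wave vector}
Let $B_{ij}$ be the entries of $M_0$ in the frame $(\bv,\bn,\be)$ of the given ray, so that $B_{21}=\kappa$ and $B_{31}=\tau$. From \eqref{ray},
\begin{equation}\label{frame}
\dot\bv=\kappa\bn-\tau\be,\qquad\dot\bn=-\kappa\bv-B_{23}\be,\qquad\dot\be=\tau\bv+B_{23}\bn .
\end{equation}
On $I$ we have $B,\dot B,\dot S/A=O(1)$, and each of $|b|$, $|\xi|$, $S/A$, $\kappa/\kappa_T$ equals $1+O(\theta)$. Also $-\dot\tau\approx1$ and $\tau\approx T-t$ there.

If $\chi$ is a covector for $M_0$, then, because $\xi\cdot b=0$,
\begin{equation}\label{cov}
\chi+\Big(\mathrm{const}-A\int_{t_0}^t\chi\cdot b\Big)\xi\quad\text{is a covector for }M-E .
\end{equation}
So the covector equation for $M-E$ has propagators of size $O(A)$. By Duhamel's formula, those for $M$ differ from them by $O(A^{-8})$. Let $\chi_0$ be the covector for $M_0$ with $\chi_0(t_0)=\be(t_0)$. Then on $[0,T]$
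\begin{equation}\label{zeta}
\zeta=\chi_0+\Big(\frac1{\theta|\xi(t_0)|}-A\int_{t_0}^t\chi_0\cdot b\Big)\xi+O(A^{-7}).
\end{equation}
Define $\bar m$ on $I$ by
\[
\ddot{\bar m}=2A\tau,\qquad\bar m(t_0)=\theta^{-1},\qquad\dot{\bar m}(t_0)=0 .
\]
It is convex, with $\theta^{-1}\le\bar m\lesssim A\theta^3$ and $\dot{\bar m}^2\le2\bar m\max_I\ddot{\bar m}\lesssim A\theta\bar m$. On $I$ we have $\chi_0=\be+O(\theta)$ and $\tau\ge0$, so \eqref{pair} gives $-A\chi_0\cdot b=(1+O(\theta))\dot{\bar m}$. Write
\[
\zeta=\zeta_3\tilde\zeta,\qquad\tilde\zeta=p\,\bv+m\,\bn+\be .
\]
It follows from \eqref{zeta} that on $I$ we have $\zeta_3=1+O(\theta)$ and
\begin{equation}\label{mp}
m=(1+O(\theta))\bar m,\qquad Ap=-(1+O(\theta))\dot{\bar m}+O(A^{-6}),\qquad|p|+\frac1m+\frac mA+\frac{Ap^2}m\lesssim\theta .
\end{equation}
Now write $\dot\zeta=-M^T\zeta$ in the frame. By \eqref{frame}, the terms $\kappa\,\zeta\cdot\bn$ and $B_{23}\,\zeta\cdot\bn$ cancel in the equations for $\zeta\cdot\bv$ and $\zeta\cdot\be$. We get $\dot\zeta_3=O(1)$ and
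\begin{equation}\label{mpdot}
\dot m=-Sp+O(m),\qquad\dot p=-2\tau+O(|p|+A^{-9}).
\end{equation}

\step{2. The amplitude}
We first ignore the damping. Write $c=c_1\bv+c_2\bn+c_3\be$, so that $c_2=-(pc_1+c_3)/m$. The equation is $\dot c=-Mc+q\tilde\zeta$ with $q=2\tilde\zeta\cdot Mc/|\tilde\zeta|^2$. By \eqref{mp},
\begin{equation}\label{zMc}
\tilde\zeta\cdot Mc=Spc_2+(m\kappa+O(1))c_1+O(m)c_3=(m\kappa+O(1))c_1+O\big(m+A|p|/m\big)c_3 .
\end{equation}
Here and below the coefficients written $O(\cdot)$ are functions of $t$ that do not depend on $c$. By \eqref{frame},
\[
\dot c_1=-Sc_2+O(1)c_1+O(1)c_3,\qquad\dot c_3=q+O(A^{-10})c_1+O(1)c_2+O(1)c_3,
\]
the two terms $\tau c_1$ having cancelled in the second equation. With \eqref{mp} and \eqref{mpdot} this becomes
\begin{equation}\label{c13}
\begin{split}
\frac d{dt}(mc_1)&=(1+O(\theta))Ac_3+O(1)\,mc_1,\\
\dot c_3&=(1+O(\theta))\frac{2\kappa_T}m c_1+O\Big(1+\frac{A|p|}{m^3}\Big)c_3 .
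\end{split}
\end{equation}
The two diagonal coefficients have integral $O(\theta)$ over $I$, since $\int_I|\dot{\bar m}|\bar m^{-3}\le\theta^2$. We remove them by integrating factors, and obtain variables $\phi=(1+O(\theta))mc_1$ and $\psi=(1+O(\theta))Ac_3$ with
\begin{equation}\label{coop}
\dot\phi=(1+O(\theta))\psi,\qquad\dot\psi=(1+O(\theta))\frac{\sigma^2}{\bar m^2}\phi .
\end{equation}
Both coefficients are positive, so this system preserves positivity and order.

From now on $c$ is the solution with $\phi(t_a)=1$ and $\psi(t_a)=\sigma\theta$. Then $\phi$ is increasing, and $r=\psi/\phi$ solves
\[
\dot r=(1+O(\theta))\sigma^2\bar m^{-2}-(1+O(\theta))r^2 .
\]
Since $2A^{-1/2}\le\sigma/\bar m\le\sigma\theta\le A^{1/2}/2$, we have $A^{-1/2}\le r\le A^{1/2}$ on $I$. Hence $\phi/A\le|c|\le\phi$. Any solution of unit length at time $s$ has variables bounded in modulus by $2A^{3/2}(\phi,\psi)/\phi(s)$ at that time, and therefore at all later times. Thus
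\begin{equation}\label{Ufor}
|U(t,s)|\le A^2\phi(t)/\phi(s)\qquad(t_a\le s\le t\le T).
\end{equation}

For $|x|\le\delta/2$ we have $\tau\approx\delta$, and so
\begin{equation}\label{msize}
|\dot{\bar m}|\approx\ell^{303}|x|,\qquad\bar m-\theta^{-1}\approx\ell^{303}x^2 .
\end{equation}
In particular $\bar m=(1+O(\theta))\theta^{-1}$ for $|x|\le\ell^{-152}$. On this interval we compare $r$ with solutions of Riccati equations with constant coefficients. These relax to $(1+O(\theta))\sigma\theta$ at the rate $\sigma\theta\approx\ell^{190}$. We conclude that
\begin{equation}\label{gain}
r=(1+O(\theta))\sigma\theta\quad\text{for }0\le x\le\ell^{-152},\qquad\phi(t_0+\ell^{-152})\ge\exp(\ell^{37})\,\phi(t_0).
\end{equation}

\subsection{Proof that the new ray is good}

\step{3. The new simple zero}
The discriminant mentioned in the introduction is
\[
\Delta=\frac{\dot{\bar m}^2}{4A}-\bar m\tau,\qquad\dot\Delta=-\bar m\dot\tau\approx\bar m,\qquad0>\Delta(t_0)=O(\ell^{-87}).
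\]
By \eqref{msize} there is $t_1\in(t_0,t_0+\delta/2)$ with $\Delta(t_1)=2\kappa_T$. On the interval $J=\{t\in[t_0,t_1]:\Delta\ge\kappa_T/2\}$ we have $x\approx\ell^{-101}$ and $m\approx\ell^{101}$. On all of $[t_0,t_1]$,
\begin{equation}\label{sizes}
m\lesssim\ell^{101},\qquad|p|\lesssim\ell^{-198},\qquad Ap^2+m\tau\lesssim\ell^4,\qquad\tfrac14Ap^2-m\tau=\Delta+O(\ell^{-6}).
\end{equation}
Put $y=c_3/c_1$ and define $z$ by $y+p/2=\sigma z/A$. Then
\[
Ay(p+y)=2\kappa_Tz^2-\tfrac14Ap^2,
\]
and $z(t_0)=1+O(\theta)$ by \eqref{gain}. From \eqref{mpdot} and \eqref{c13},
\[
m\dot y=2\kappa_T-Ay(p+y)+O(\theta)(1+Ap^2+Ay^2)+O(m|y|).
\]
As long as $t\le t_1$ and $1/2\le z\le2$ we have $|y|\lesssim\ell^{-198}$. Adding $m\dot p/2$ and using \eqref{sizes}, we get
\begin{equation}\label{zdot}
\frac\sigma A\,m\dot z=2\kappa_T(1-z^2)+\Delta+O(\ell^{-6}).
\end{equation}
Since $\Delta\ge\Delta(t_0)$, the function $z$ cannot go below $1-\ell^{-5}$. When $z\ge1+\ell^{-5}$, \eqref{zdot} and the bound $\Delta\le P^Cx\bar m$ give $\dot z\le P^C\ell^{200}x$. Integrating up to $x\approx\ell^{-101}$, we find that
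\begin{equation}\label{z}
z=1+O(\ell^{-2})\qquad\text{on }[t_0,t_1].
\end{equation}

Let $\bv',\bn',\be',\kappa',\tau'$ be attached to the ray $(\zeta,c)$ for $M$. In the coordinates of the old frame, $\tilde\zeta=(p,m,1)$ and $\tilde c:=c/c_1=(1,y_2,y)$, where $y_2=-(p+y)/m$. We have
\[
\tau'=\pm\frac{\Theta}{|\tilde\zeta||\tilde c|^2},\qquad\Theta=(\tilde\zeta\times\tilde c)\cdot M\tilde c,\qquad\tilde\zeta\times\tilde c=(my-y_2,\;1-py,\;py_2-m).
\]
Since $M\tilde c=(Sy_2,0,0)+(B+E)\tilde c$, it follows that
\begin{equation}\label{Theta}
\Theta=\kappa-m\tau-Sy(p+y)+\Theta_1=\kappa-m\tau+\tfrac14Sp^2-2\kappa_T\frac SAz^2+\Theta_1 .
\end{equation}
The remainder $\Theta_1$ is the sum of $-Sy_2^2$ and of finitely many monomials in $m,p,y,y_2$ and the entries of $B$ and $E$. Each monomial has at most one factor $m$, and at least one factor $y$, $y_2$ or $E_{ij}$. Thus $\Theta_1=O(\ell^{-16})$, and \eqref{sizes} and \eqref{z} give
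\begin{equation}\label{Theta2}
\Theta=\Delta-\kappa_T+O(\ell^{-2})\qquad\text{on }[t_0,t_1].
\end{equation}

On $J$, \eqref{zdot} gives $\dot z=O(\ell^{99})$. There $m,p,y,y_2$ are of size at most $\ell^{101}$, $\ell^{-198}$, $\ell^{-198}$, $\ell^{-299}$, and by \eqref{mpdot} their derivatives obey the same bounds multiplied by $\ell^{101}$. Hence $\dot\Theta_1=O(\ell^{85})$. Also $-\dot m\tau+\frac12Sp\dot p=O(\ell^4)$ by \eqref{mpdot}. Differentiating \eqref{Theta}, we obtain
\begin{equation}\label{Thetadot}
\dot\Theta=-m\dot\tau+O(\ell^{99})\approx\ell^{101}\qquad\text{on }J .
\end{equation}
By \eqref{Theta2} and \eqref{Thetadot}, $\Theta$ has exactly one zero $T'$ in $[t_0,t_1]$. It lies in $J$, at distance $\approx\ell^{-101}$ from the left end of $J$. Choose the sign of $\be'$ so that $\tau'=-\Theta/(|\tilde\zeta||\tilde c|^2)$. On $J$ the denominator is $\approx\ell^{101}$ and has derivative $O(\ell^{202})$. Therefore
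\begin{equation}\label{tau'}
-\dot\tau'\approx1\quad\text{on }[T'-A^{-1},T'],\qquad\tau'\ge A^{-1}(T'-t)\quad\text{on }[t_0,T'].
\end{equation}
Finally, \eqref{zMc} gives $\kappa'(T')=\kappa_T+O(\theta)$. This proves (G2) for the new ray.

\step{4. The past, and the majorant}
Let $\chi$ be the covector in (G3) for the old ray. Then $\chi_0=\chi+O(\delta)$ on $[0,T]$. So for $t\le t_a$,
\[
\Big|\int_t^{t_0}\chi_0\cdot b\,\Big|\ge\theta^3/P-O(\delta)\ge\theta^3/(2P).
\]
By \eqref{zeta}, every vector $g\perp\zeta(t)$ then satisfies $A|\xi\cdot g|\lesssim\theta^{-3}|g|$, and hence $|g\cdot Mg|\lesssim\ell^{30}|g|^2$. An undamped amplitude satisfies $\frac d{dt}|g|^2=-2g\cdot Mg$. It follows that
\begin{equation}\label{Uback}
|U(t,s)|\le\exp\big(\tfrac12\ell^{31}|t-s|\big)\qquad(s,t\in[0,t_a]).
\end{equation}
Define
\[
h(t)=e^{\ell(t-T')}\frac{\phi(t)}{\phi(T')}\quad\text{on }[t_a,T'],\qquad h(t)=h(t_a)\exp\big(\ell^{31}(t_a-t)\big)\quad\text{on }[0,t_a].
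\]
Then \eqref{maj} follows from \eqref{Ufor} and \eqref{Uback}. By \eqref{gain}, $h\le\exp(-\ell^{36})$ on $[0,t_0]$, and $h\le1$ everywhere.

We now restore the damping and normalize, by multiplying $c$ by $\exp(\int_t^{T'}\lambda')/|c(T')|$. The new $c$ satisfies $|c(t_a)|\le A^2h(t_a)$. So $h$ is a majorant, and $|c|\le A^6h$ on $[0,T']$ by \eqref{maj}. This proves (G1).

\step{5. The condition (G3)}
Let $\chi_1$ be the covector for $M$ with $\chi_1(t_0)=\bv(t_0)$. By \eqref{cov}, its coordinates on $[t_0,T']$ are $(1,-(1+O(\theta))Ax,0)+O(\theta)$. Since $\tau$ decreases, $\dot{\bar m}$ is concave, and so $0\le x\dot{\bar m}\le2(\bar m-\theta^{-1})$. Using $p+y=p/2+\sigma z/A$, \eqref{mp} and \eqref{z}, we get
\[
\chi_1\cdot\tilde c=1-\frac{x\dot{\bar m}}{2\bar m}+(1+O(\theta))\frac{\sigma zx}{\bar m}+O(\theta)\ge\frac{\theta^{-1}+\sigma x/2}{\bar m}-O(\theta)\ge\ell^{-3},
\]
where the last step uses \eqref{msize} and $x\lesssim\ell^{-101}$.

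Let $\chi'$ be the covector for $M$ with $\chi'(T')=\be'(T')$. By \eqref{pair},
\[
\frac d{dt}\,\frac{\chi'\cdot c}{\chi_1\cdot c}=-2\tau'\,\frac{(\chi'\cdot\be')(\chi_1\cdot\bv')-(\chi_1\cdot\be')(\chi'\cdot\bv')}{(\chi_1\cdot\bv')^2}.
\]
The numerator on the right is $\pm\det(\chi',\chi_1,\zeta)/|\zeta|$, and the determinant is constant because $M$ is traceless. At $T'$ the numerator equals $\chi_1\cdot\bv'\ge\ell^{-4}$. So it is at least $A^{-C}$ on $[t_0,T']$. Since $\chi'\cdot c$ vanishes at $T'$, \eqref{tau'} gives
\[
\chi'\cdot c\ge A^{-C}(T'-t)^2|c|\qquad\text{on }[t_0,T'].
\]
Moreover $|c|\ge1/2$ on $[T'-A^{-2},T']$, because $M=O(A)$. Hence $\int_t^{T'}\chi'\cdot c\ge A^{-C}(T'-t)^3$ for $t\ge t_0$. On $[0,t_0]$ we have $|\chi'\cdot c|\le A^C\exp(-\ell^{36})$, which is much smaller than the integral over $[t_0,T']$. This proves (G3), and Theorem \ref{thm:ode} follows. \qed

\section{Exact localized waves}\label{sec:wave}

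In this section we show that a ray with a majorant is realized by an exact solution of \eqref{NS}.

\begin{theorem}\label{thm:wave}
Let $u$ be $P$-regular on $[0,T]$. Let $w$ be a layer over $u$, possibly zero, with wave vector $K$, and suppose that $u^+=u+w$ solves \eqref{NS}. Let $K'\in\Z^3$ with $k'/2\le|K'|\le2k'$, and put
\[
M^+(t)=\nabla u^+(t,X^+(t,0)),\qquad\Xi(t)=F^+(t,0)^{-T}K',\qquad\zeta=\Xi/|\Xi(T)| .
\]
Suppose that $(\zeta,c)$ is a ray for $M^+$ with damping $\nu|\Xi|^\alpha$, and that it has a majorant $h$ based at some $t_a\in[0,T]$. Then there is a layer $w'$ over $u^+$, with parameters $(P',A',k')$ and wave vector $K'$, such that $u^{++}=u^++w'$ is a smooth solution of \eqref{NS} on $[0,T]$, and:
\begin{enumerate}
\item[(a)] $\nabla u^{++}(t,X^{++}(t,0))=M^++A'c\otimes\zeta+E'$ with $|E'|+|\dot E'|\le A'^{-10}$;
\item[(b)] $[W'(t)]_{K',1/P'}\le h(t)+e^{-\ell}$;
\item[(c)] $|\nabla w'(t,x)|\le1/A'$ whenever $x\in\T$ and $\dist(x,X^+(t,0))\ge1/A$.
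\end{enumerate}
Here $W'=(F^+)^{-1}(w'\circ X^+)$, and $X^{++}=X^+\circ Y'$ where $Y'$ is the flow of $W'$.
\end{theorem}

\begin{proof}
Let $N=A'$. In this proof $f\lesssim g$ means $|f|\le N^Cg$; all such factors $N^C$ are less than $k'^{1/100}$. We write $M=\nabla u^+$ and $D_t=\partial_t+u^+\cdot\nabla$. The \emph{label} of $x$ at time $t$ is $a=X^+(t)^{-1}(x)$. The phase is $\varphi=K'\cdot a$, so that $D_t\varphi=0$ and $\nabla\varphi=(F^+)^{-T}K'$.

\step{1. Weights and domains}
By Lemma \ref{lem:flow} and Cauchy's estimate, $M$ and $\nabla\varphi/k'$, as functions of the label in $\mathcal T_K(1/(8P))$, are bounded by $A^C$ and are $A^C$-Lipschitz for $|\cdot|_K$. So on a tube $\mathcal T_K(A^{-C})$ we have $|\Re\nabla\varphi|\ge\max(A^{-C}k',4|\Im\nabla\varphi|)$. On this tube we define the holomorphic functions
\[
\bn=\frac{\nabla\varphi}{(\nabla\varphi\cdot\nabla\varphi)^{1/2}},\qquad\Pi=I-\bn\otimes\bn,\qquad\mathcal M=-\Pi M\Pi+D_t\bn\otimes\bn-\bn\otimes D_t\bn,
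\]
where $D_t\bn=-\Pi M^T\bn$. The equation $D_tg=\mathcal Mg$ has the solution $\bn$, preserves the condition $g\cdot\bn=0$, and under this condition is the undamped amplitude equation in \eqref{ray}. So its propagator $\mathcal U(t,s,a)$ satisfies $|\mathcal U(t,s,0)|\le1+|U(t,s)|$.

Let $d(a)$ be the minimum of $1$ and the $|\cdot|_K$-distance from $\Re a$ to $(2\pi\Z)^3$. Then $|\mathcal M(t,a)-\mathcal M(t,0)|\le A^C(d(a)+|\Im a|_K)$. Fix $L=A^C\ge A^5$ with a large enough absolute exponent, and set
\[
\Omega(t,a)=h(t)\exp\big(-L(2-|t-t_a|)\,d(a)\big)\le h(t)\le1 .
\]
By \eqref{maj}, Duhamel's formula and Gronwall's lemma, for $a\in\mathcal T_K(6/L)$ and $s$ between $t_a$ and $t$,
\begin{equation}\label{Uw}
e^{\ell|t-s|}|\mathcal U(t,s,a)|\le CA^4\frac{h(t)}{h(s)}e^{Ld(a)|t-s|}=CA^4\frac{\Omega(t,a)}{\Omega(s,a)} .
\end{equation}

The domains are defined through the flow $X$ of $u$, not through $X^+$. For real $n\in[0,2N]$ let
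\[
\mathcal D_n(t)=X\big(t,\mathcal T_K(\rho_n(t))\big),\qquad\rho_n(t)=\big(5-|t-t_a|-n/N\big)/L .
\]
Since $k^{-1/10}$ is much smaller than $1/L$, Lemma \ref{lem:flow} and the bi-Lipschitz bound on $X$ give the following facts.
\begin{itemize}
\item Points of $\mathcal D_0(t)$ have labels in $\mathcal T_K(6/L)$, and $\varphi$ is admissible at these points.
\item A complex trajectory of $u^+$ which is in $\mathcal D_n(t)$ at time $t$ is in $\mathcal D_n(s)$ at every time $s$ between $t_a$ and $t$.
\item $\mathcal D_n(t)$ contains the ball of radius $N^{-2}>\varrho$ around each point of $\mathcal D_{n+1/3}(t)$. On such a ball $\Omega$ varies by a bounded factor.
\item $\mathcal D_{2N}(t)$ contains $\Sigma_{1/N}$ and $X^+(t,\Sigma_{k^{-2}})$.
\end{itemize}
For functions that are continuous in $t$ and holomorphic in $x$ we put
\[
|g|_n=\sup_t\sup_{\mathcal D_n(t)}\frac{|g|}\Omega,\qquad|g|^0_n=\sup_t\sup_{\mathcal D_n(t)}\frac{|g|}h .
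\]
In both norms a derivative costs a factor $\lesssim1$ if $n$ is increased by $1/3$.

\step{2. Two linear problems}
For $1\le|j|\le N$ let $\lambda_j=\nu(j^2\nabla\varphi\cdot\nabla\varphi)^{\alpha/2}$. By \eqref{alpha}, $|\lambda_j|\le P\le\ell$. The problem
\begin{equation}\label{O}
D_tg+Mg+\lambda_jg+q\nabla\varphi=f,\qquad g\cdot\nabla\varphi=0
\end{equation}
is solved by integrating $D_tg=(\mathcal M-\lambda_j)g+\Pi f$ along trajectories and setting $q=\nabla\varphi\cdot(f-2Mg)/(\nabla\varphi\cdot\nabla\varphi)$. By \eqref{Uw}, the solution with $g(t_a)=0$ satisfies
\begin{equation}\label{Oest}
|g|_n+k'|q|_n\lesssim|f|_n .
\end{equation}
For $j=0$ we use instead the problem
\begin{equation}\label{Mean}
\PP(D_tg+Mg+\nu\Lambda^\alpha g)=\PP f,\qquad\dv g=0,\qquad g(t_a)=0 .
\end{equation}
This is \eqref{pert} with $\iota=0$. Apply Proposition \ref{prop:lwp} with $R=P$, $\gamma=1/L$ and radius $\rho_{n+1/3}(t)$. By \eqref{sup}, the norm of $f\circ X(s)$ is $\lesssim h(s)|f|_n^0$. By \eqref{maj}, $\exp(P^{C_1}|t-s|)h(s)\le A^4h(t)$. So we obtain a solution with
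\begin{equation}\label{Mest}
|g|^0_{n+1/3}\lesssim|f|^0_n .
\end{equation}
It is essential here that the growth rate in \eqref{lwp} is a power of $P$ and not of $A$.

\step{3. The expansion}
Let $\mathcal G(a)$ be the periodization of $\exp(-L^2(a\cdot a+(K\cdot a)^2))$, normalized by $\mathcal G(0)=1$. On $\mathcal T_K(6/L)$ we have $|\mathcal G|\le Ce^{-L^2d^2/2}\le Ce^{-2Ld}$. From now on $(g,q)$ denotes the solution of \eqref{O} with $j=1$, $f=0$ and
\[
g(t_a)=A'|\Xi(T)|^{-1}\,\mathcal G\,\Pi c(t_a).
\]
By \eqref{Uw} and the definition of a ray,
\begin{equation}\label{main}
|g|_0+k'|q|_0\le A'A^C/k',\qquad g\otimes\nabla\varphi=A'c\otimes\zeta\quad\text{at the label }a=0 .
\end{equation}

We construct amplitudes $g^n_j$ for $1\le n\le N$ and $|j|\le n$, with pressures $q^n_j$ when $j\ne0$; all other amplitudes are zero. We start with $(g^1_{\pm1},q^1_{\pm1})=\pm(g,q)/(2i)$ and $g^1_0=0$. Put $w^n_0=g^n_0$ and $\mathcal E^n_0=0$, and for $j\ne0$ put
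\[
w^n_j=\Pi_jg^n_j,\qquad\mathcal E^n_j=(M-M^T)(w^n_j-g^n_j)+(\nu\Lambda^\alpha_j-\lambda_j)g^n_j+\frac{\nabla q^n_j}{ij}.
\]
For $2\le n\le2N$ let
\[
\mathcal N^n_j=\sum_{n_1+n_2=n}\ \sum_{j_1+j_2=j}\big(w^{n_1}_{j_1}\cdot(\nabla+ij_2\nabla\varphi)\big)w^{n_2}_{j_2}.
\]
For $2\le n\le N$, we define $g^n_j$ by solving \eqref{O} if $j\ne0$, and \eqref{Mean} if $j=0$, with zero data at $t_a$ and with $f=-\mathcal E^{n-1}_j-\mathcal N^n_j$. At real points, the terms of index $-j$ are the conjugates of those of index $j$.

Let $\epsilon=k'^{-1/7}$. We claim that
\begin{equation}\label{ind}
|g^n_j|_n+k'|q^n_j|_n\le N^2k'^{-1}\epsilon^{n-1}\quad(j\ne0),\qquad|g^n_0|^0_n\le k'^{-7/6}\epsilon^{n-1}.
\end{equation}
For $n=1$ this is \eqref{main}. If it holds at order $n$, then part 1 of Lemma \ref{lem:osc}, the identity $\Pi g_j^n=g_j^n$ and \eqref{alpha} give, for $j\ne0$,
\begin{equation}\label{errs}
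|w^n_j-g^n_j|_{n+1/3}+|\mathcal E^n_j|_{n+1/3}+k'^{-1}|w^n_j\cdot\nabla\varphi|_{n+1/3}\lesssim k'^{-4/3}\epsilon^{n-1}.
\end{equation}
Suppose that \eqref{ind} holds at all orders below $n$. The sum $\mathcal N^n_j$ has at most $CN^2$ terms. Those with $j_1=0$ and $j_2\ne0$ are of size $k'^{-7/6}\epsilon^{n-2}$, and they occur only when $j\ne0$. By \eqref{errs}, all the others are of size at most $k'^{-4/3}\epsilon^{n-2}$. When $j\ne0$, one of the two factors in each term carries the weight $\Omega$. Hence
\begin{equation}\label{Nest}
|\mathcal N^n_j|_{n-1/3}\lesssim k'^{-7/6}\epsilon^{n-2}\quad(j\ne0),\qquad|\mathcal N^n_0|^0_{n-1/3}\lesssim k'^{-4/3}\epsilon^{n-2},
\end{equation}
with constants independent of $n$. Now \eqref{Oest} and \eqref{Mest} give \eqref{ind} at order $n$, because $k'^{-1/6}=\epsilon k'^{-1/42}$ and the factor $k'^{-1/42}$ absorbs $N^C$. This proves the claim. The bound \eqref{Nest} then holds for all $n\le2N$.

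\step{4. The exact solution}
By Lemma \ref{lem:flow}, $u^+$ is $k^C$-regular, and in particular $P'$-regular. Write $[f]=[f\circ X^+]_{K',\rho}$. Here $\rho=k^{-C}$ is small enough for Lemma \ref{lem:op} to apply to $X^+$, and it will be halved a bounded number of times. Call $f$ \emph{negligible} if $\sup_t[f]\le k'^{-N/C}$. This property is preserved by $\nabla$, $\PP$, $\nu\Lambda^\alpha$, and by multiplication by functions of norm at most $k'^C$.

We first observe that
\begin{equation}\label{negl}
\Phi(D)(e^{ij\varphi}f)-e^{ij\varphi}\Phi_jf\quad\text{is negligible if $1\le|j|\le N$ and $|f|\le1$ on $\mathcal D_N$.}
\end{equation}
Indeed, by \eqref{sup} and Lemmas \ref{lem:op} and \ref{lem:osc}, each of the two terms has norm at most $k'^Ce^N$. By part 2 of Lemma \ref{lem:osc}, the Fourier coefficients of the difference in the label variable are also at most $k'^{-N/5}$. Take the geometric mean of the two bounds on each coefficient, and sum at radius $\rho/4$.

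Let
\[
\mathfrak m=\sum_{n,j}e^{ij\varphi}g^n_j,\qquad\tilde w=\PP\mathfrak m .
\]
By \eqref{negl}, $\tilde w=\sum e^{ij\varphi}w^n_j$ up to a negligible term. So \eqref{sup} and \eqref{main}--\eqref{errs} give
\begin{equation}\label{wsize}
[g\sin\varphi]\le\frac{A'k^C}{k'},\qquad[\tilde w-g\sin\varphi]\lesssim k'^{-8/7},\qquad[\tilde w(t)]\lesssim\frac{h(t)}{k'}+k'^{-N/C}.
\end{equation}
Since $g\cdot\nabla\varphi=0$, we also have $[\tilde w\cdot\nabla\varphi]\lesssim k'^{-1/7}$. Now $K'\cdot(F^+)^{-1}\tilde w=\tilde w\cdot\nabla\varphi$. Thus $\tilde w$ is a layer over $u^+$ with parameters $(A',k')$ and radius $1/R$, for some $R=k^C$, and \eqref{layer} holds with a factor of two to spare.

The residual of $u^++\tilde w$ in \eqref{NS} is $\mathcal R=\PP(D_t\tilde w+M\tilde w+\nu\Lambda^\alpha\tilde w+\tilde w\cdot\nabla\tilde w)$. The operators $D_t+M^T$ and $\Lambda^\alpha$ map gradients to gradients, and $\mathfrak m-\tilde w$ is a gradient. Therefore
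\[
\mathcal R=\PP\big[D_t\mathfrak m+M\mathfrak m+(M-M^T)(\tilde w-\mathfrak m)+\nu\Lambda^\alpha\mathfrak m+\tilde w\cdot\nabla\tilde w\big].
\]
Insert \eqref{negl}, \eqref{O} and \eqref{Mean}, and note that $-e^{ij\varphi}q^n_j\nabla\varphi$ and $e^{ij\varphi}\nabla q^n_j/(ij)$ differ by a gradient. The sum telescopes, and up to a negligible term
\[
\mathcal R=\PP\sum_je^{ij\varphi}\Big(\mathcal E^N_j+\sum_{N<n\le2N}\mathcal N^n_j\Big).
\]
By \eqref{errs}, \eqref{Nest} and \eqref{sup}, $\mathcal R$ is negligible.

Apply Proposition \ref{prop:lwp} to $u^+$ and $\tilde w$, with the primed parameters, $R=k^C$, $\iota=1$, $f=-\mathcal R$ and $\rho_0=2\gamma=R^{-C_1}$. Since $R^{C_1}\le N$, its smallness hypothesis holds and its solution $z$ is negligible. Set $w'=\tilde w+z$. Then $u^++w'$ solves \eqref{NS}. It is analytic in $x$, hence smooth in $(t,x)$ by the equation. The field $w'$ satisfies \eqref{wsize} with a radius $k^{-C}\ge1/P'$. So it is a layer and satisfies (b).

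\step{5. The velocity gradient}
Let $r=w'-g\sin\varphi$, so that $[r]\lesssim k'^{-8/7}$. By \eqref{comm} and \eqref{O},
\[
D_tw'=Mw'-2\PP(Mw')-\nu\Lambda^\alpha w'-\PP(w'\cdot\nabla w'),\qquad D_tg=Mg-2\Pi Mg-\lambda_1g .
\]
By \eqref{negl} and Lemma \ref{lem:osc}, we may replace $\PP(Mg\sin\varphi)$ by $\Pi Mg\sin\varphi$, and $\nu\Lambda^\alpha(g\sin\varphi)$ by $\lambda_1g\sin\varphi$, with errors $\lesssim k'^{-4/3}$. The terms linear in $r$ are $\lesssim k'^{-8/7}$ by Lemma \ref{lem:op} and \eqref{alpha}. In the label variable $w'\cdot\nabla$ is $W'\cdot\nabla_a$, and $|\hat W'\cdot\eta|\le|\hat W'|_{K'}|\eta|_*$; hence $[w'\cdot\nabla w']\lesssim k'^{-1/7}k'^{-1}$. Altogether $[D_tr]\lesssim k'^{-8/7}$.

As a function of $t$ and the label,
\[
\nabla u^{++}=H_0+H_1,\qquad H_0=M+g\otimes\nabla\varphi\,\cos\varphi,\qquad H_1=\nabla g\,\sin\varphi+\nabla r .
\]
A derivative of $r$ costs a factor $\lesssim k'$. So on $\mathcal T_{K'}(\rho)$ we have
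\[
|H_0|+|\partial_tH_0|\lesssim1,\qquad|H_1|+|\partial_tH_1|\lesssim k'^{-1/7}.
\]
By Cauchy's estimate, the same bounds hold for the Lipschitz constants of these functions with respect to $|\cdot|_{K'}$. By \eqref{main}, $H_0(t,0)=M^++A'c\otimes\zeta$, so
\[
E'(t)=(H_0+H_1)(t,Y'(t,0))-H_0(t,0).
\]
Lemma \ref{lem:flow} gives $|Y'(t,0)|_{K'}+|\partial_tY'(t,0)|_{K'}\le4k'^{-1/10}$. Therefore $|E'|+|\dot E'|\lesssim k'^{-1/10}$, which proves (a).

Finally, a point as in (c) has $d(a)\ge A^{-4}$, because $|F^+|\le A^3$. At such a point $\Omega\le e^{-A}$, and so $|\nabla w'|\lesssim e^{-A}+k'^{-1/7}$. This proves (c).
\end{proof}

\section{Blow-up for smooth solutions}\label{sec:blow}

A \emph{stage} with parameter $P$ consists of a $P$-regular solution $u$ on an interval $[0,T]$, a layer $w$ over $u$ such that $u^+=u+w$ is a smooth solution of \eqref{NS}, and a $P$-good ray $(\xi,b)$ for $M_0=\nabla u(t,X(t,0))$, such that $M=\nabla u^+(t,X^+(t,0))$ has the form \eqref{M}.

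Fix $\beta\in(0,1)$. We increase $Q$ so that $Q(1-\beta)\ge5$, and we set $\alpha_0=Q^{-6}$. Let $\alpha,\nu,\varepsilon,\bar u$ be as in Theorem \ref{thmB}.

\begin{lemma}[The first stage]\label{lem:first}
For all sufficiently large $P$ there is a stage with parameter $P'$ for which $T=1/\ell$ and $\|u(0)-\bar u\|_{C^\beta}<\varepsilon/2$.
\end{lemma}

\begin{proof}
Let $\bv=(1,0,1)/\sqrt2$, $\bn=(0,1,0)$ and $\be=(1,0,-1)/\sqrt2$. Approximate $\bar u$ by a divergence-free trigonometric polynomial, and add a suitable fixed multiple of $j^{-1}\be\sin(j(x_1+x_3))$ with $j$ large. This gives a divergence-free trigonometric polynomial $V_0$ with
\[
\|V_0-\bar u\|_{C^\beta}<\varepsilon/4,\qquad\be\cdot\nabla V_0(0)\bv=0 .
\]
Let $V=V_0+sV_1$, where $V_1=(\sin x_2,\sin x_1,0)$. Since $\alpha\le1$, \eqref{NS} has an analytic solution with data $V$ on a two-sided time interval. Indeed, the Galerkin approximations are bounded in the norm $\sum\jp\eta e^{(1-\gamma|t|)|\eta|}|\hat u(\eta)|$ for $|t|\le1/(2\gamma)$ when $\gamma$ is large.

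Along the trajectory starting at the origin, consider the ray with initial value $(\bn,\bv)$. At the initial time $\tau=0$ for every $s$, and $\kappa$ is an affine function of $s$ with slope $1/\sqrt2$. By \eqref{frame}, at the same time,
\[
\dot\tau=\kappa(B_{23}+B_{32})+\be\cdot\dot M\bv,\qquad\dot M=-\big((\nabla V)^2+\nabla^2\pi+\nu\nabla\Lambda^\alpha V\big)(0).
\]
This is a quadratic polynomial in $s$. Its leading coefficient is its value for $V=V_1$ and $\nu=0$. The field $V_1$ is a steady Euler flow which vanishes at the origin, so in that case $\dot M=0$ and $\kappa=B_{23}=B_{32}=1/\sqrt2$. The leading coefficient is therefore $1$. We can thus fix a small $s$ with $\kappa\ne0$, $\dot\tau\ne0$ and $\|V-\bar u\|_{C^\beta}<\varepsilon/4$. Changing the signs of $\bv$ and $\be$ if needed, we have $\kappa>0>\dot\tau$.

Now take $P$ large and $T=1/\ell$. Translate time so that $u(T)=V$, and take $X(T)=\id$. Then $u$ is $P$-regular on $[0,T]$ and $\|u(0)-\bar u\|_{C^\beta}<\varepsilon/2$. We apply Theorem \ref{thm:wave} with $w=0$, $K=(k,0,0)$, $K'=k'\bn$, and the ray with $(\zeta,c)(T)=(\bn,\bv)$. Its damping is at most $P$, and $PT$ is small. So $1/2\le|c|\le2$, and $h=1$ is a majorant based at $0$. Conditions (G1) and (G2) hold with parameter $P'$ by continuity. By \eqref{pair}, the covector in (G3) satisfies $\chi\cdot c\ge(T-t)^2/P$, which gives (G3). Part (a) of Theorem \ref{thm:wave} shows that we have a stage.
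\end{proof}

\begin{lemma}[The next stage]\label{lem:next}
Given a stage with parameter $P$, there is a stage with parameter $P'$ on an interval $[0,T']$, with $T-\delta<T'<T$, whose regular solution is $u^+$. Its layer satisfies part (c) of Theorem \ref{thm:wave}, and
\begin{equation}\label{small}
[W'(t)]_{K',1/P'}\le2e^{-\ell}\qquad(0\le t\le T-\delta).
\end{equation}
\end{lemma}

\begin{proof}
The covectors for $M$ are the functions $F^+(t,0)^{-T}\zeta_0$ with $\zeta_0$ constant. Choose $\zeta_0$ so that the value at $t_0$ is $\be(t_0)+\theta^{-1}\bn(t_0)$. By Lemma \ref{lem:flow}, $|\zeta_0|\le A^C$. Let $K'$ be an integer vector closest to $k'\zeta_0/|\zeta_0|$. Then the covector $|\zeta_0|\Xi/k'$ differs from the chosen one by at most $A^C/k'$, so it satisfies \eqref{zeta0}. By \eqref{alpha}, $\lambda'=\nu|\Xi|^\alpha\le P$. Theorem \ref{thm:ode} gives $T'$ and an $A^C$-good, hence $P'$-good, ray with a majorant. Restrict $u$ and $w$ to $[0,T']$ and apply Theorem \ref{thm:wave}.
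\end{proof}

\begin{proof}[Proof of Theorems \ref{thmA} and \ref{thmB}]
It suffices to prove Theorem \ref{thmB}. The two lemmas give stages with parameters $P_n$, $n\ge1$, where $P_{n+1}=P_n^{Q^3}$ and $P_1$ is as large as we wish. We index all objects by $n$. Thus $u_{n+1}=u_n+w_n$ and $T_n-\delta_n<T_{n+1}<T_n$. The times decrease to a limit $T_*$ with $T_n-T_*\le2\delta_n$. For large $P_1$ we have $0<1/P_1-2\delta_1\le T_*<T_1<\varepsilon$.

\step{1. Convergence}
By Lemma \ref{lem:flow} and interpolation, $\|w_n(t)\|_{C^\beta}\le CA_n^3k_n^{\beta-1}\le1/A_n$. So
\[
u=u_1+\sum_{n\ge1}w_n
\]
converges in $C([0,T_*];C^\beta)$, and $u_0=u(0)$ is within $\varepsilon$ of $\bar u$ in $C^\beta$.

Let $t\le T_*-\delta_n$. By \eqref{small}, $w_{n+1}(t)$ extends holomorphically to a strip of width $k_{n+1}^{-2}$ and is bounded there by $k_{n+1}e^{-\ell_n}$. Now $k_{n+1}^2=\ell_n^{s_0}$, where $s_0=800Q^4$ does not depend on $n$. By Cauchy's estimate, for all $m\ge0$,
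\[
\|\nabla^mw_{n+1}(t)\|_{L^\infty}\le C^m\,m!\,\ell_n^{s_0(m+1)}e^{-\ell_n}\le B^{m+1}(m!)^{s_0+1}e^{-\ell_n/2},
\]
with $B$ depending only on $Q$. The right side is summable in $n$, and each $u_n$ is analytic. So the series converges in the Gevrey class $s=s_0+1$, uniformly on compact subintervals of $[0,T_*)$. Hence $u$ is a smooth solution of \eqref{NS} on $[0,T_*)$, and $u_0$ is of Gevrey class $s$.

\step{2. Blow-up}
Let $x_n(t)=X_n(t,0)$ and let $t\in[T_*-\delta_n,T_*]$. Then $T_n-t\le3\delta_n$, so $|b_n||\xi_n|\ge3/4$, and \eqref{M} gives
\[
|\nabla u_{n+1}(t,x_{n+1}(t))|\ge A_n/2 .
\]
Since $u_{n+1}$ is $P_{n+1}$-regular, $\|\nabla^2u_{n+1}\|_{L^\infty}\le A_{n+1}$. Also $\|u-u_{n+1}\|_{L^\infty}\le2A_{n+1}^3/k_{n+1}\le A_{n+1}^{-2}$. So there is a point $y$ with
\[
|y-x_{n+1}(t)|=A_{n+1}^{-1},\qquad|u(t,y)-u(t,x_{n+1}(t))|\ge\tfrac14A_nA_{n+1}^{-1}.
\]
It follows that $\|\nabla u(t)\|_{L^\infty}\ge A_n/4$ on $[T_*-\delta_n,T_*)$. Since $A_n\delta_n=\ell_n^{303}\to\infty$, this proves \eqref{blow}, and $T_*$ is the maximal time of existence. Taking $t=T_*$ and using $A_{n+1}=A_n^{Q^3}$, we see that $u(T_*)\notin C^{\beta'}$ for $\beta'>1-Q^{-3}$.

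\step{3. The singular point}
By Lemma \ref{lem:flow}, $|x_{n+1}(t)-x_n(t)|\le1/A_n$. So $x_n$ converges uniformly on $[0,T_*]$ to a continuous curve $x_\infty$. By part (c) of Theorem \ref{thm:wave}, $|\nabla w_{n+1}(t,x)|\le1/A_{n+1}$ when $\dist(x,x_\infty(t))\ge2/A_n$. Thus $\sum\nabla w_n$ converges locally uniformly away from the graph of $x_\infty$. Since $u$ is smooth before $T_*$, the last assertion of the theorem holds with $x_*=x_\infty(T_*)$.
\end{proof}

\section{Conclusion}

Elgindi and Jeong \cite{EJ} reduced blow-up in an acute corner to an ODE at one point, and asked whether a singularity could survive when the data are made both smooth and localized. The layer cascades replace the corner by an infinite chain of ODEs along one trajectory. We have shown that this chain has a regime in which each link gains the exponential of a power of the next frequency, and that this is enough to overcome a dissipation of small positive order without a force.

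The restriction on $\alpha$ enters only through \eqref{alpha}, which ensures that every wave can be stored in the initial data. To reach much larger orders one would presumably need the flow to create its own high frequencies shortly before they are used. It would also be interesting to treat the whole space, and the $2D$ Boussinesq system with dissipation in both equations. The latter needs a new version of Theorem \ref{thm:ode}, since in two dimensions the component $p$ of the wave vector is not at our disposal.

\end{document}
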